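\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\HH}{\mathbf H}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pn}{\medskip\par\noindent}

\begin{document}
\title{Two-bridge link groups in braid groups,\\ and homologically pseudo-Anosov surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We embed the group of every two-bridge link of determinant $p\ge3$ in the braid group on $p$ strands. For a knot, the Burau representation at $-1$ restricts to Riley's parabolic representation. We then study the Galois orbits of the roots of a family of Riley polynomials. This yields closed surface subgroups of $\Sp(2g,\Z)$, which lift to the mapping class group, such that every mapping class inducing one of their non-trivial elements is pseudo-Anosov.
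\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g\ge2$. Its mapping class group $\Mod(\Sigma_g)$ acts on $H_1(\Sigma_g;\Z)$ through $\Sp(2g,\Z)$. We call a symplectic matrix \emph{homologically pseudo-Anosov} if all the mapping classes inducing it are pseudo-Anosov. Criteria for this were given by Casson and Bleiler \cite{CB} and by Margalit and Spallone \cite{MS}. We are concerned with the question of whether this property can hold for all the non-trivial elements of a closed surface group.

This is the homological form of the problem of purely pseudo-Anosov surface subgroups, see \cite{FM,Re}. The first such subgroups were found by Kent and Leininger \cite{KL}. They map the figure-eight knot group to the mapping class group of a torus with three marked points, restrict to surface subgroups, and pass to branched covers. The homology of these covers has an invariant subspace coming from the torus, and the pseudo-Anosov property is proved geometrically. We know of no earlier surface subgroup for which it follows from the action on homology.

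Let $B_p$ be the braid group on $p=2g+1$ strands. Lifting braids to the double branched cover gives homomorphisms $B_p\to\Mod(\Sigma_g)\to\Sp(2g,\Z)$. We answer the question as follows.

\pn
{\bf Theorem.} {\em There is a closed orientable surface group $\Gamma$, of genus at least $2$, with the following property. For every large enough prime $p=2g+1\equiv1\pmod 6$, there is a homomorphism $\Gamma\to B_p$ whose composite $\theta:\Gamma\to\Sp(2g,\Z)$ satisfies:
\begin{enumerate}
\item $\theta$ is injective, and $\log\|\theta(\gamma)\|\ge c|\gamma|-C$ for some $c,C>0$, where $|\gamma|$ is the word length;
\item for every $\gamma\ne1$, the matrix $\theta(\gamma)$ has $2g$ distinct eigenvalues and is homologically pseudo-Anosov.
\end{enumerate}}

\pn
{\bf Corollary.} {\em Every $\Sigma_g$-bundle over a closed surface with homological monodromy $\theta$ has a Gromov hyperbolic fundamental group. At least one such bundle exists, and it can be chosen hyperelliptic.}

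\pn
We claim no priority for the bare existence of surface bundles with hyperbolic fundamental group. The content of the corollary is that hyperbolicity is forced by the action on homology.

The proof has a topological part and an arithmetic part. The topological part is an embedding theorem.

\pn
{\bf Theorem \ref{thm:embed}.} {\em The group of a two-bridge link of determinant $p\ge3$ is isomorphic to a subgroup of $B_p$.}

\pn
For instance, $\sigma_1\sigma_3^{-1}$ and $\sigma_2^{-1}\sigma_4$ generate a copy of the figure-eight knot group in $B_5$. For the torus links, Theorem \ref{thm:embed} is Crisp's embedding of the dihedral Artin groups \cite{Cr}. For a hyperbolic link, the results of Wise \cite{Wi} and of Kim and Koberda \cite{KK} embed some subgroup of finite index in some braid group. Here the whole group is embedded, by an explicit formula.

The embedding splits the complex homology of $\Sigma_g$ into planes indexed by the roots of the Riley polynomial of the knot. The arithmetic part concerns these roots, for the knots of fraction $(6k+1)/3$. The groups of these knots are all quotients of a single link group, in which we choose $\Gamma$. In Proposition \ref{prop:pairs} we show that any two roots can be moved by one Galois automorphism, the first to a region where $\Gamma$ is quasi-Fuchsian, the second to a region where it almost fixes a point. A non-trivial element of $\Gamma$ therefore has different traces on the two planes. In Proposition \ref{prop:idem} we use an interpolation identity at the roots to exclude the remaining splittings of the homology.

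The idea of taking surface groups from a link group which acts by moving points is due to Kent and Leininger. Our sign computation is the one used for Chebyshev diagrams by Koseleff and Pecker \cite{KP}. The block matrices of Section \ref{sec:homology} are those of Thurston's construction \cite{Th}, with mixed signs as in \cite{Hi}. Heights have been applied to trace fields of Dehn fillings before, see \cite{GJ}.

Section \ref{sec:embed} contains the proof of the embedding theorem. In Section \ref{sec:family} we parametrise the representations of our family of knots by a rational curve. Section \ref{sec:galois} is devoted to Galois orbits, and the Theorem and its Corollary are deduced in Section \ref{sec:surface}.

\section{Two-bridge link groups in braid groups}\label{sec:embed}

\subsection{Presentations and Riley polynomials}

Let $p\ge3$, and let $q$ be odd and prime to $p$, with $0<q<p$. Up to mirror image, every two-bridge link of determinant $p$ is one of the links $S(p,q)$. We put
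\[
\varepsilon_i=(-1)^{\lfloor iq/p\rfloor}=\operatorname{sign}\sin(iq\pi/p),\qquad 1\le i\le p-1 .
\]
Since $q$ is odd, $\varepsilon_{p-i}=\varepsilon_i$. Write $a_n=a$ for odd $n$ and $a_n=b$ for even $n$. The group of $S(p,q)$ is
\[
G(p,q)=\langle a,b\mid w\,a_p=b\,w\rangle,\qquad
w=a_1^{\varepsilon_1}a_2^{\varepsilon_2}\cdots a_{p-1}^{\varepsilon_{p-1}},
\]
where $a$ and $b$ are meridians, see \cite[Chapter 12]{BZ}. The link is hyperbolic unless $q=1$ or $q=p-1$, see \cite{Me}.

Following Riley \cite{Ri}, let $W=(W_{ij})$ be the matrix obtained from $w$ by substituting
\[
A=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
B=\begin{pmatrix}1&0\\X&1\end{pmatrix}
\]
for $a$ and $b$. The \emph{Riley polynomial} $R\in\Z[X]$ is $W_{11}$ if $p$ is odd and $W_{12}$ if $p$ is even. It has degree $\lfloor (p-1)/2\rfloor$ and leading coefficient $\pm1$. If $p$ is odd, then $R(0)=1$.

Suppose that $S(p,q)$ is hyperbolic. Its holonomy lifts to $\SL(2,\C)$, and after multiplication by a sign character both meridians have trace $2$. This faithful representation is then conjugate to $(A,B)$ for some value $X_0\ne0$. Comparing the first rows in the defining relation gives $R(X_0)=0$.

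\subsection{A trivial braid}

In $B_p$ we consider
\[
\alpha=\prod_{i\ \mathrm{odd}}\sigma_i^{\varepsilon_i},\qquad
\beta=\prod_{i\ \mathrm{even}}\sigma_i^{\varepsilon_i}.
\]
The factors of each product commute.

\begin{proposition}\label{prop:hom}
There is a homomorphism $\Phi:G(p,q)\to B_p$ with $\Phi(a)=\alpha$ and $\Phi(b)=\beta$.
\end{proposition}

\begin{proof}
For $j\in\Z/p$ and $\frac12\le\tau\le2p+\frac12$, consider the point
\[
P_j(\tau)=\Bigl(\cos\frac{\pi(\tau+2j)}p,\ \cos\frac{\pi(\frac12+2jq)}p\Bigr).
\]
The second coordinates are constant and pairwise distinct. Each point therefore stays on its own horizontal line and returns to its initial position, so the resulting braid is trivial. We now read this braid from the order of the first coordinates.

If $\tau$ is not an integer, each interval $\bigl(\cos\frac{i\pi}p,\cos\frac{(i-1)\pi}p\bigr)$, $1\le i\le p$, contains exactly one first coordinate. We say that the corresponding point is in position $i$. At an integer time $n$ there is one crossing for each $i\equiv n\pmod 2$ with $1\le i\le p-1$. It involves the points $P_j$ and $P_l$ with
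\[
n+2j\equiv i,\qquad n+2l\equiv-i\pmod{2p},
\]
and $P_j$ passes from position $i$ to position $i+1$. The second coordinate of $P_j$ minus that of $P_l$ is
\[
\cos\frac{\pi(\frac12-qn+qi)}p-\cos\frac{\pi(\frac12-qn-qi)}p
=2\sin\frac{\pi(qn-\frac12)}p\,\sin\frac{\pi qi}p .
\]
We take as $\sigma_i$ the crossing for which this difference is positive. Let $\delta_n$ be the sign of $\sin\bigl(\pi(qn-\frac12)/p\bigr)$. Then time $n$ contributes $\alpha^{\delta_n}$ if $n$ is odd and $\beta^{\delta_n}$ if $n$ is even. The word $a_1^{\delta_1}\cdots a_{2p}^{\delta_{2p}}$ is thus trivial when evaluated at $(\alpha,\beta)$.

We have $\delta_n=\varepsilon_n$ for $1\le n\le p-1$. As $q$ is odd, we also have $\delta_p=1$ and $\delta_{p+n}=-\delta_n$. Since $a_{p+n}=a_{p-n}$ and $\varepsilon_{p-n}=\varepsilon_n$, our word is $w\,a_p\,w^{-1}b^{-1}$.
\end{proof}

\subsection{The action on homology}\label{sec:homology}

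Let $H$ be the first integral homology of the double cover of a disc branched at $p$ points. It has a basis $c_1,\dots,c_{p-1}$ with intersection numbers $\langle c_i,c_{i+1}\rangle=1$ and $\langle c_i,c_j\rangle=0$ for $|i-j|>1$. The braid $\sigma_i$ lifts to a Dehn twist. For a suitable orientation it acts by $\xi\mapsto\xi+\langle\xi,c_i\rangle c_i$, see \cite[Sections 6.3 and 9.4]{FMa}. If $p=2g+1$, then $H=H_1(\Sigma_g;\Z)$, and this action is the Burau representation at $-1$.

Put $\Lambda=\Z[X]/(R)$.

\begin{proposition}\label{prop:burau}
The $G(p,q)$-module $H$ contains a submodule isomorphic to $\Lambda^2$, on which $a$ and $b$ act by $A$ and $B$. If $p$ is odd, this submodule is all of $H$.
\end{proposition}

\begin{proof}
Let $O$ and $E$ be the sublattices spanned by the $c_i$ of odd and of even index. Then $\alpha=1+N$ and $\beta=1+N'$ on $H$, where
\[
N\xi=\sum_{i\ \mathrm{odd}}\varepsilon_i\langle\xi,c_i\rangle c_i,\qquad
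N'\xi=\sum_{i\ \mathrm{even}}\varepsilon_i\langle\xi,c_i\rangle c_i .
\]
The map $N$ vanishes on $O$, and $N'$ vanishes on $E$. The matrices of $N:E\to O$ and $N':O\to E$ are bidiagonal, with entries $\pm1$. Hence $N'$ is onto $E$, and $N$ is injective on $E$, with $NE=O$ when $p$ is odd.

Let $J$ be the endomorphism $N'N$ of $E$. We embed $E\oplus E$ in $H$ by $(\xi,\eta)\mapsto N\xi+\eta$. The image is invariant, it is all of $H$ for odd $p$, and
\[
\alpha(\xi,\eta)=(\xi+\eta,\eta),\qquad \beta(\xi,\eta)=(\xi,J\xi+\eta).
\]
These are the matrices $A$ and $B$ with $X=J$.

The defining relation shows that $w$ sends the image of $a_p-1$ onto the image of $b-1$, which is $E$. For odd $p$ this reads $w(NE)=E$, so $W_{11}(J)=0$. For even $p$ it reads $w(E)=E$, so $W_{12}(J)=0$. In both cases $R(J)=0$.

Finally, $J$ is tridiagonal in the basis $c_2,c_4,\dots$, with entries $\pm1$ next to the diagonal. So $c_2$ generates $E$ as a $\Z[J]$-module. Since the rank of $E$ is the degree of $R$, we get $E\cong\Lambda$.
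\end{proof}

\begin{theorem}\label{thm:embed}
The homomorphism $\Phi:G(p,q)\to B_p$ is injective.
\end{theorem}

\begin{proof}
If $S(p,q)$ is hyperbolic, the parameter $X_0$ of its holonomy is a root of $R$. By Proposition \ref{prop:burau}, this faithful representation occurs in $H\otimes\C$.

If $q=1$, then $G(p,1)$ is the Artin group of type $I_2(p)$ and $\Phi$ is its standard map to the Artin group of type $A_{p-1}$, which is injective by \cite{Cr}. If $q=p-1$, then $\varepsilon_i=(-1)^{i-1}$, and replacing $b$ by $b^{-1}$ reduces to the case $q=1$.
\end{proof}

\begin{example}
Table \ref{tab:first} gives the first embeddings.
\begin{table}[ht]
\centering
\begin{tabular}{ccccc}
Link & $(p,q)$ & $\alpha$ & $\beta$ & $R$\\ \hline
$3_1$ & $(3,1)$ & $\sigma_1$ & $\sigma_2$ & $X+1$\\
$4_1$ & $(5,3)$ & $\sigma_1\sigma_3^{-1}$ & $\sigma_2^{-1}\sigma_4$ & $X^2-X+1$\\
$5_2$ & $(7,3)$ & $\sigma_1\sigma_3^{-1}\sigma_5$ & $\sigma_2\sigma_4^{-1}\sigma_6$ & $X^3+X^2+2X+1$\\
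Whitehead & $(8,3)$ & $\sigma_1\sigma_3^{-1}\sigma_5^{-1}\sigma_7$ & $\sigma_2\sigma_4^{-1}\sigma_6$ & $-X(X^2+2X+2)$\\ \hline
\end{tabular}
\caption{Images of the meridians, and Riley polynomials}\label{tab:first}
\end{table}
\end{example}

\section{The knots $S(6k+1,3)$}\label{sec:family}

From now on $p=6k+1$ and $q=3$. Thus $g=3k$ and
\[
w=(ab)^k(ba)^{-k}(ab)^k .
\]
We write $R_k$ for the Riley polynomial and $\Lambda_k=\Z[X]/(R_k)$. The degree of $R_k$ is $3k$, and its roots are algebraic units.

\subsection{A rational parameter for the roots}

Let $x$ and $x^{-1}$ be the eigenvalues of $AB$, so that $x+x^{-1}=X+2$. By the Cayley--Hamilton theorem,
\[
(AB)^k=\begin{pmatrix}u&s\\Xs&v\end{pmatrix},\qquad
(BA)^k=\begin{pmatrix}v&s\\Xs&u\end{pmatrix},\qquad
s=\frac{x^k-x^{-k}}{x-x^{-1}},
\]
where $u,v,s\in\Z[X]$ satisfy $u-v=Xs$ and $uv-Xs^2=1$. We define the following elements of $\Z[X]$:
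\[
d=u-v,\qquad e=1+d^2,\qquad z=d+d^3=de,\qquad t=u+v=x^k+x^{-k}.
\]

\begin{lemma}\label{lem:param}
We have $R_k=ue+d$. At every root of $R_k$, the numbers $d$ and $e$ are algebraic units, and
\begin{equation}\label{eq:param}
X=-z^2,\qquad u=-\frac de,\qquad s=-\frac1{de^2},\qquad t=-\frac{d(3+d^2)}e .
\end{equation}
\end{lemma}

\begin{proof}
Multiplying the three matrices which make up $W$, we find
\[
R_k=u^3-Xs^2(2u-v)=u^3-(uv-1)(2u-v)=ue+d .
\]
At a root, $e=0$ would force $d=0$, which is absurd. Hence $u=-d/e$, and $t=2u-d$ has the stated value. Moreover $Xs^2=u(u-d)-1=-1/e^2$. Together with $Xs=d$, this gives $X=-d^2e^2$ and the value of $s$. As $X$ is a unit, so are $d$ and $e$.
\end{proof}

\begin{lemma}\label{lem:deriv}
At every root of $R_k$ we have
\begin{equation}\label{eq:deriv}
-de^3(X+4)R_k'=2k\,e\,(1+3d^2)+3+d^4 .
\end{equation}
In particular, the roots of $R_k$ are simple.
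\end{lemma}

\begin{proof}
We have $X=(x-1)^2/x$ and $d=(x^k-x^{-k})(x-1)/(x+1)$. Differentiating with respect to $X$ gives $t'=ks$ and $(X+4)d'=kt+2s$. From $R_k=ue+d$ and $2u=t+d$ we obtain, at a root,
\[
2R_k'=e(t'+d')+2(2ud+1)d'=kes+\frac{3+d^4}{e}\,d' .
\]
We multiply by $X+4=4-d^2e^2$ and substitute \eqref{eq:param}. Formula \eqref{eq:deriv} then follows from the identity
\[
e(4-d^2e^2)+d^2(3+d^2)(3+d^4)=4+12d^2 .
\]
The right-hand side of \eqref{eq:deriv} is congruent modulo $2$ to the unit $e^2$, so it is not zero.
\end{proof}

In the sequel we also regard $d$ as a complex variable. Then $e$, $z$ and $t$ denote the rational functions of $d$ given above, which do not depend on $k$.

\subsection{A curve of representations}

Let $G_\infty=G(12,5)$, with its generators renamed $a$ and $m$. Thus
\[
G_\infty=\langle a,m\mid Vm=mV\rangle,\qquad
V=a\,m\,a^{-1}m^{-1}a\,m\,a\,m^{-1}a^{-1}m\,a .
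\]
In $G(p,3)$, put $m=(ab)^k$. Then $w=ma^{-1}m^{-1}am$, and $ab=awaw^{-1}=Vm^{-1}$. So $V$ commutes with $m$, and we obtain a homomorphism
\[
\pi_k:G_\infty\to G(p,3),\qquad a\mapsto a,\quad m\mapsto(ab)^k .
\]

\begin{proposition}\label{prop:curve}
For $d\ne\pm\sqrt{-1}$, there is a representation $\rho_d:G_\infty\to\SL(2,\C)$ with
\[
\rho_d(a)=\begin{pmatrix}1&d+d^3\\0&1\end{pmatrix},\qquad
\rho_d(m)=\frac1{1+d^2}\begin{pmatrix}-d&-1\\1&-d(2+d^2)\end{pmatrix}.
\]
It has the following properties.
\begin{enumerate}
\item If $X$ is a root of $R_k$, then the composite of $\pi_k$ with the representation $(A,B)$ is conjugate to $\rho_{d(X)}$.
\item The image of $\rho_0$ lies in $\mathrm{SO}(2)$.
\item For a root $d_*$ of $d^2+d+2$, the representation $\rho_{d_*}$ is a lift of the holonomy of the hyperbolic link $S(12,5)$. We have $z(d_*)=2$.
\end{enumerate}
\end{proposition}

\begin{proof}
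At a root of $R_k$, conjugate $A$ and $(AB)^k$ by $\mathrm{diag}(z^{1/2},z^{-1/2})$. By \eqref{eq:param}, we get the two displayed matrices. They therefore satisfy the relation of $G_\infty$ for $3k$ values of $d$. As $k$ is arbitrary, they satisfy it identically. This proves the existence of $\rho_d$ and statement 1. Statement 2 is clear.

The Riley polynomial of $S(12,5)$, in a variable $Y$, is
\[
Y^5+2Y^4+4Y^3+4Y^2+3Y+2=(Y+1)(Y^2+1)(Y^2+Y+2).
\]
In the representation with parameter $Y$, the traces of $am$ and $ama^{-1}m^{-1}$ are $2+Y$ and $2+Y^2$. If $Y=-1$ or $Y^2=-1$, one of them equals $1$, and the image has torsion. So the parameter of the holonomy is a root $d_*$ of the last factor. We have
\[
t-2=-\frac{(d+1)(d^2+d+2)}{e},\qquad z-2=(d-1)(d^2+d+2).
\]
The traces of $a$, $m$ and $am$ under $\rho_{d_*}$ are thus $2$, $2$ and $t+d_*=2+d_*$. These three traces determine an irreducible representation up to conjugacy.
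\end{proof}

\subsection{Degree, height and location of the roots}

Let $h$ be the absolute logarithmic Weil height, and let
\[
K=\{d\in\C: d+d^3\in[-2,2]\}.
\]
From now on, $k$ tends to infinity through values for which $p=6k+1$ is prime. There are infinitely many of them, by Dirichlet's theorem.

\begin{lemma}\label{lem:roots}
The following hold uniformly over the roots of $R_k$.
\begin{enumerate}
\item The degree of $d$ over $\Q$ tends to infinity.
\item $h(x)\to0$.
\item The distance from $d$ to $K$ tends to $0$.
\item $k\,|e|\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Reduce modulo a prime of $\Q(x)$ above $2$. Then $A^2=B^2=1$, and the relation $WA=BW$ becomes $(AB)^p=1$. As $X$ is a unit, $x$ does not reduce to $1$. So its reduction has order $p$, and $[\Q(x):\Q]>\log_2p$. The field $\Q(d)=\Q(X)$ has index at most $2$ in $\Q(x)$.

2. The functions $2-z^2=x+x^{-1}$ and $t=x^k+x^{-k}$ have degrees $6$ and $3$ in $d$. Hence $2h(x)=6h(d)+O(1)$ and $2k\,h(x)=3h(d)+O(1)$, with absolute constants. This gives $(2k-1)h(x)=O(1)$.

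3. Choose $x$ with $|x|\ge1$, so that $|x|^k\le|t|+1$. When $d\to\infty$, we have $|x|\sim|d|^6$ and $|t|\sim|d|$. Consequently $d$ and $x$ are bounded independently of $k$. Using \eqref{eq:param} and $(x-1)^2=-xz^2$, we find an absolute constant $C$ such that
\begin{equation}\label{eq:two}
|x|^k\le C/|e|,\qquad |x|-1\le C|e| .
\end{equation}
Thus $(|x|-1)\,|x|^k\le C^2$, and $|x|\to1$. Since $z^2=2-x-x^{-1}$, the number $z$ approaches $[-2,2]$.

4. Suppose that $k|e|$ is bounded along a sequence of roots. Then $|x|^k$ is bounded, by the second inequality of \eqref{eq:two}, and so is $t$. But $e\to0$, so $|t|=|d(3+d^2)|/|e|$ tends to infinity.
\end{proof}

\section{Galois orbits of the roots}\label{sec:galois}

\subsection{Points of small height}

We need two results of Diophantine geometry. Let $\nu$ be the probability measure $dz/(\pi\sqrt{4-z^2})$ on $[-2,2]$. We define a probability measure $\mu$, whose support is $K$, by
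\[
\int\varphi\,d\mu=\frac13\int\sum_{d+d^3=z}\varphi(d)\;d\nu(z).
\]
For $d\in\overline\Q$, put $\hat h(d)=h(x)$, where $x+x^{-1}=2-z(d)^2$.

\begin{theorem}[Yuan]\label{thm:yuan}
Let $r\ge1$, and let $(P_n)$ be a sequence in $\overline\Q^{\,r}$. Suppose that every proper algebraic subset contains only finitely many of its terms, and that $\hat h$ tends to $0$ on each coordinate. Then the uniform probability measures on the Galois orbits of the $P_n$ converge weakly to $\mu^{r}$.
\end{theorem}

This is \cite[Theorem 3.1]{Yu} for the variety $(\mathbf P^1)^r$. On each factor we take the pull-back, by the map $d\mapsto z$, of $\mathcal O(1)$ with the canonical metric of the polynomial $z^2-2$. The resulting bundle is ample and semipositive. Its height function is the sum of the values of $\hat h$, and its normalised curvature measure at the infinite place is $\mu^r$. This height is non-negative and vanishes on a Zariski dense set, so the variety itself has height $0$.

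\begin{theorem}[Zhang \cite{Zh}, see also {\cite[Theorem 4.2.2]{BG}}]\label{thm:zhang}
Suppose that an irreducible curve in $(\overline\Q^{\,*})^2$ contains a sequence of distinct points $(x_1,x_2)$ with $h(x_1)+h(x_2)\to0$. Then it has an equation $x_1^ix_2^j=\zeta$, where $i$ and $j$ are coprime and $\zeta$ is a root of unity.
\end{theorem}

\subsection{Pairs of roots}

\begin{proposition}\label{prop:pairs}
Let $U_1,U_2\subset\C$ be open sets which meet $K$. If $k$ is large, then for any two distinct roots $X_1,X_2$ of $R_k$ there is $\sigma\in\mathrm{Gal}(\overline\Q/\Q)$ such that
\[
d(\sigma X_1)\in U_1\qquad\text{and}\qquad d(\sigma X_2)\in U_2 .
\]
\end{proposition}

\begin{proof}
Suppose that there is an infinite sequence of values of $k$, each with a pair of roots for which the conclusion fails. Let $(d_1,d_2)$ be the corresponding points. Their Galois orbits miss $U_1\times U_2$, an open set of positive measure for $\mu^2$. By Lemma \ref{lem:roots} and Theorem \ref{thm:yuan}, infinitely many of these points lie on an algebraic curve.

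For $\lambda=1,2$, choose $x_\lambda$ as above and put $y_\lambda=x_\lambda^k$. We have
\begin{equation}\label{eq:xy}
x_\lambda+x_\lambda^{-1}=2-z(d_\lambda)^2,\qquad y_\lambda+y_\lambda^{-1}=t(d_\lambda).
\end{equation}
These equations do not involve $k$. Hence infinitely many of the points $(d_1,d_2,x_1,x_2,y_1,y_2)$ lie on one irreducible curve $Z$, on which \eqref{eq:xy} holds identically. The degrees of $d_1$ and $d_2$ tend to infinity, so none of $d_1,d_2,x_1,x_2$ is constant on $Z$.

By Theorem \ref{thm:zhang}, we have $x_1^ix_2^j=\zeta$ on $Z$, with $i$ and $j$ coprime and non-zero. At our points, $y_1^iy_2^j=\zeta^k$ takes finitely many values. Therefore $y_1^iy_2^j$ is also constant on $Z$.

Consider a point of the smooth projective model of $Z$ where $d_\lambda=\pm\sqrt{-1}$, and let $n_\lambda\ge1$ be the order of $1+d_\lambda^2$ there. The function $z(d_\lambda)$ has a zero of order $n_\lambda$, and $t(d_\lambda)$ has a pole of order $n_\lambda$. By \eqref{eq:xy},
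\[
\operatorname{ord}(x_\lambda-1)=n_\lambda,\qquad \operatorname{ord}y_\lambda=\pm n_\lambda .
\]
Now choose a point where $d_1=\sqrt{-1}$. At this point $x_2$ is finite and non-zero, so $d_2$ is finite. On the other hand $y_2$ has a zero or a pole, so $d_2$ is a pole of $t$. Hence $d_2=\pm\sqrt{-1}$, and the formulas above apply to both indices.

We deduce that $\zeta=1$. The equality $x_1^i-1=x_2^{-j}-1$ gives $n_1=n_2$, and the constancy of $y_1^iy_2^j$ gives $|i|n_1=|j|n_2$. So $|i|=|j|=1$ and $x_2=x_1^{\pm1}$. This contradicts $X_1\ne X_2$.
\end{proof}

\subsection{Idempotents of $\Lambda_k$}

We do not know whether $R_k$ is irreducible. The next statement is a sufficient substitute.

\begin{proposition}\label{prop:idem}
If $k$ is large, the only idempotents of $\Lambda_k$ are $0$ and $1$.
\end{proposition}

\begin{proof}
For every $F\in\Lambda_k$ we have
\begin{equation}\label{eq:euler}
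\sum_{R_k(X)=0}\frac{F(X)}{R_k'(X)}\in\Z .
\end{equation}
Indeed, by Lagrange interpolation at the roots, this sum is up to sign the coefficient of $X^{3k-1}$ in the remainder of $F$ modulo $R_k$. This identity goes back to Euler.

Since $R_k(0)=1$, the element $X$ is invertible in $\Lambda_k$. We put $f=(1+3d^2)z/X\in\Lambda_k$. By \eqref{eq:param} and \eqref{eq:deriv}, at each root
\[
\frac{f}{R_k'}=\frac{(4-z^2)(1+3d^2)e^2}{2k\,e\,(1+3d^2)+3+d^4}.
\]
The polynomial $1+3d^2$ has no zero on $K$, because $z$ is not real at its roots. Statements 3 and 4 of Lemma \ref{lem:roots} then give, uniformly over the roots,
\[
\frac{f}{R_k'}=\frac1{2k}\Bigl((4-z^2)(1+d^2)+o(1)\Bigr).
\]

The sum of $1+d^2$ over the three solutions of $d+d^3=z$ is $1$, and $\int z^2\,d\nu=2$. Hence
\[
\int(4-z^2)(1+d^2)\,d\mu=\frac23 .
\]
The numbers $d$ stay in a bounded set. By Lemma \ref{lem:roots} and Theorem \ref{thm:yuan} with $r=1$, the average of $(4-z^2)(1+d^2)$ over a Galois orbit of roots tends to $\frac23$, uniformly in the orbit. So, uniformly over the non-empty Galois-invariant sets $S$ of roots,
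\begin{equation}\label{eq:sum}
\sum_{X\in S}\frac{f(X)}{R_k'(X)}=\frac{|S|}{3k}\,\bigl(1+o(1)\bigr).
\end{equation}

Let $\iota$ be a non-zero idempotent, and let $S$ be the set of roots where $\iota=1$. The left-hand side of \eqref{eq:sum} is an integer, by \eqref{eq:euler} applied to $F=\iota f$. For large $k$ the right-hand side is not zero. Consequently $|S|\ge3k(1-o(1))$, and $S$ contains more than half of the roots. This cannot hold for both $\iota$ and $1-\iota$, so $\iota=1$.
\end{proof}

\section{The surface group}\label{sec:surface}

\subsection{Two regions of the curve}

The holonomy of $S(12,5)$ identifies $G_\infty$ with a lattice contained in $\mathrm{PSL}(2,\Z[d_*])$, and $\Z[d_*]$ is the ring of integers of $\Q(\sqrt{-7})$. So $G_\infty$ has finite index in a Bianchi group. Every Bianchi group contains cocompact Fuchsian subgroups, see \cite[Section 9.6]{MR}. As $G_\infty$ is torsion free, it contains a closed orientable surface group $\Gamma$ which acts cocompactly, under $\rho_{d_*}$, on a plane of $\HH^3$. We fix $\Gamma$ and a finite generating set.

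\begin{lemma}\label{lem:regions}
There are open neighbourhoods $U_1$ of $d_*$ and $U_2$ of $0$, and constants $c,C>0$, with the following properties. Let $o\in\HH^3$ be the point fixed by $\mathrm{SU}(2)$, and let $d_1\in U_1$ and $d_2\in U_2$.
\begin{enumerate}
\item For all $\gamma\in\Gamma$, we have $\dist(o,\rho_{d_1}(\gamma)o)\ge c|\gamma|-C$.
\item If $\gamma\ne1$, then $\rho_{d_1}(\gamma)$ is loxodromic, and $\tr\rho_{d_1}(\gamma)\ne\tr\rho_{d_2}(\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The orbit map of $\rho_{d_*}|_\Gamma$ is a quasi-isometric embedding. This property is stable under small deformations, with uniform constants, by the local-to-global principle for quasi-geodesics \cite[Chapter 3]{CDP}. This gives $U_1$, $c$, $C$ and statement 1.

The representation $\rho_0$ fixes $o$. We choose $U_2$ so that every generator of $\Gamma$ moves $o$ by at most $c/2$ under $\rho_{d_2}$.

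For $\gamma\ne1$, the stable length $|\gamma|_\infty=\lim|\gamma^n|/n$ is positive. The translation length of $\rho_{d_1}(\gamma)$ is at least $c|\gamma|_\infty$, and that of $\rho_{d_2}(\gamma)$ is at most $c|\gamma|_\infty/2$. The trace determines the translation length, so statement 2 follows.
\end{proof}

\subsection{Proof of the Theorem}

We use the homomorphism $\Phi\circ\pi_k:\Gamma\to B_p$, and we denote by $\theta$ its action on $H=H_1(\Sigma_g;\Z)$. Both $d_*$ and $0$ belong to $K$. We take $k$ so large that Proposition \ref{prop:idem} holds, and that Proposition \ref{prop:pairs} holds for the sets of Lemma \ref{lem:regions}.

By Proposition \ref{prop:burau}, we have $H=\Lambda_k^2$. The roots of $R_k$ are simple, so
\[
H\otimes\C=\bigoplus_{R_k(X)=0}H_X ,
\]
where each $H_X$ is a plane. By Proposition \ref{prop:curve}, the action of $\Gamma$ on $H_X$ is conjugate to $\rho_{d(X)}$.

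Some root satisfies $d(X)\in U_1$. For $T\in\SL(2,\C)$ we have $\dist(o,To)=2\log\|T\|$. Lemma \ref{lem:regions} therefore shows that $\theta$ is injective and gives the inequality of statement 1, with new constants.

\pn
\emph{The eigenvalues.} Let $\gamma\ne1$. Its trace on $H_X$ is the value at $X$ of an element $\tau_\gamma\in\Lambda_k$. Suppose that $\tau_\gamma(X_1)=\tau_\gamma(X_2)$ for two distinct roots. This equality is preserved by Galois automorphisms, so Proposition \ref{prop:pairs} contradicts Lemma \ref{lem:regions}. The $g$ traces are thus pairwise distinct.

Moreover, every root has a conjugate at which $\gamma$ is loxodromic. So no eigenvalue of $\theta(\gamma)$ is a root of unity. In particular the two eigenvalues on each $H_X$ are different, and $\theta(\gamma)$ has $2g$ distinct eigenvalues.

\pn
\emph{The invariant splittings.} Suppose that $H=H'\oplus H''$, where the two sublattices are orthogonal and invariant under $\theta(\gamma)$. The restriction of $\theta(\gamma)$ to each of them is symplectic, so its set of eigenvalues is closed under inversion. The eigenvalues being simple, $H'\otimes\C$ is a sum of some of the planes $H_X$, and $H''\otimes\C$ is the sum of the others.

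The projection onto $H'$ therefore acts on each $H_X$ by the scalar $0$ or $1$. It preserves $\Lambda_k^2$, so it sends $(1,0)$ to $(\iota,0)$, where $\iota\in\Lambda_k$ takes these scalars as its values at the roots. Thus $\iota$ is an idempotent. By Proposition \ref{prop:idem}, one of $H'$ and $H''$ is zero.

\pn
\emph{The mapping classes.} We finish with the argument of \cite{CB}. Let $\phi\in\Mod(\Sigma_g)$ induce $\theta(\gamma)$, and suppose that $\phi$ is not pseudo-Anosov. By the Nielsen--Thurston classification, some power $\phi^n$, $n\ge1$, preserves an oriented essential simple closed curve and its two sides.

If the curve does not separate, $\theta(\gamma^n)$ has the eigenvalue $1$. If it separates, $\theta(\gamma^n)$ preserves an orthogonal splitting of $H$ into two non-zero sublattices. Since $\gamma^n\ne1$, both cases have been excluded. \qed

\subsection{Proof of the Corollary}

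Let $\Theta:\Gamma\to\Mod(\Sigma_g)$ be any homomorphism inducing $\theta$. By the Theorem, $\Theta$ is injective and all the non-trivial elements of its image are pseudo-Anosov. The word length of $\Theta(\gamma)$ in $\Mod(\Sigma_g)$ is at least a positive multiple of $\log\|\theta(\gamma)\|$, so the image is undistorted.

Bestvina, Bromberg, Kent and Leininger \cite{BBKL} proved that a finitely generated, undistorted, purely pseudo-Anosov subgroup is convex cocompact. The extension of $\pi_1(\Sigma_g)$ by a convex cocompact subgroup is Gromov hyperbolic, see \cite{Ha,MjS}. This extension is the fundamental group of the bundle with monodromy $\Theta$.

The composite $\Gamma\to B_p\to\Mod(\Sigma_g)$ is such a homomorphism, and it takes its values in the hyperelliptic subgroup. As $g\ge2$, it is the monodromy of a bundle, see \cite[Section 5.6]{FMa}. \qed

\section{Conclusion}

The embedding of Theorem \ref{thm:embed} is explicit and holds for every $p\ge3$. The surface subgroups are obtained only in genus $g=(p-1)/2$, for large primes $p\equiv1\pmod 6$, and our proof gives no value for the threshold. It would be interesting to find the least genus for which $\Sp(2g,\Z)$ contains such a surface group.

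Our argument uses the integral structure of the homology, through Proposition \ref{prop:idem}. We have not proved that the characteristic polynomials of the matrices $\theta(\gamma)$ are irreducible over $\Q$. We leave open whether a closed surface subgroup of a mapping class group can have this stronger property.

\end{document}
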